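\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Tor}{\operatorname{Tor}}
\begin{document}

\title{Infinitely many tight contact structures of infinite torsion
on toroidal manifolds\footnote{AMS classification: 57K33, 53D10, 57R58.
Keywords: tight contact structure, Giroux torsion, bypass, toroidal manifold.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed irreducible toroidal $3$-manifolds that carry infinitely
many pairwise non-isomorphic tight contact structures, all of infinite Giroux
torsion.

\medskip
\centerline{\bf R\'esum\'e}
\medskip
Nous construisons des vari\'et\'es toro\"\i dales, closes et irr\'eductibles,
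sur lesquelles les structures de contact tendues de torsion infinie forment
une infinit\'e de classes d'isomorphie.
\end{abstract}

\section{Introduction}

The \emph{torsion} of a contact $3$-manifold is the supremum of the integers
$n$ for which it contains a copy of
$$\bigl(T^2\times[0,2\pi n],\ \ker(\cos\theta\,dx-\sin\theta\,dy)\bigr).$$
The purpose of this paper is to prove the following theorem. It gives a
negative answer to the question of V.~Colin, E.~Giroux and K.~Honda
\cite[Question~5]{CGH}, who ask whether every tight contact structure on a
closed manifold has finite torsion.

\begin{theorem}\label{main}
There are infinitely many closed, orientable, irreducible, toroidal
$3$-manifolds, each of which carries infinitely many pairwise non-isomorphic
tight contact structures of infinite torsion.
\end{theorem}

Colin \cite{Co2}, and independently Honda, W.~Kazez and G.~Mati\'c
\cite{HKM2}, found infinitely many universally tight structures on every
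closed orientable irreducible toroidal manifold. They insert more and more
torsion along a torus, and the main step is to show that the torsion stays
finite \cite[Th\'eor\`eme~4.6]{Co2}. Conversely, each finite value of the
torsion is taken by only finitely many isomorphism classes of tight structures
on a given closed manifold \cite[Th\'eor\`eme~6]{CGH}. Finiteness of the
torsion was known on torus bundles \cite{Gi2}, along normal tori in universally
tight manifolds \cite{Co1}, and along homologically non-trivial tori when the
twisted contact invariant is not a torsion element \cite[Corollary~5]{GH}. It
was conjectured to hold for all tight structures; see \cite[Lecture~10]{We}.

Theorem~\ref{main} shows that the value $\infty$ does occur, and that this one
value can account for infinitely many structures. Unlike the theorem of
\cite{Co2,HKM2}, it cannot hold on every toroidal manifold, since it fails on
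$T^3$. We prove that our structures are tight, and make no claim that they are
universally tight.

The examples come from two thickened tori glued along three discs. A bypass
that is trivial for one torus, and so is always available, becomes essential
for the other when it is pushed across a disc. After six such exchanges the
discs are back in their initial state, and each torus has gained a full turn.
Tightness is proved with sutured Floer homology, and is carried over to a
closed manifold by means of a cyclic cover.

Several ideas are borrowed. Moving bypasses across discs is Honda's state
traversal \cite{Ho2}. The description of dividing sets by graphs is close to
that of T.~K\'alm\'an and D.~Mathews \cite{KM}. Our closed manifolds are
modelled on the contact closures of J.~Baldwin and S.~Sivek \cite{BS}, and
Lemma~\ref{disc} plays the role of R.~Zarev's pairing theorem \cite{Za}. To
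tell the structures apart we bound the torsion along a third torus in a cover,
as in \cite{Co2}, using the divisibility argument of P.~Ghiggini and Honda
\cite{GH}.

\medskip
We now fix some terminology. Manifolds are oriented, and contact structures
are positive and cooriented. Boundaries are convex \cite{Gi1}; the dividing set
$\Gamma$ cuts them into regions $R_+$ and $R_-$. A dividing set on a surface
with boundary is \emph{$\partial$-parallel} if it consists of arcs cutting off
disjoint half-discs. A \emph{contact $1$-handle} is a tight ball attached along
two discs, each containing one dividing arc.

A \emph{bypass} \cite{Ho1} is attached along a disc whose dividing set
consists of three parallel chords. Seen from the side of the attachment, it
turns these chords clockwise through $\pi/3$, or equivalently counterclockwise
through $2\pi/3$. The three positions of the chords form a \emph{bypass
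triangle}. A bypass is \emph{trivial} if the layer it adds is an invariant
collar. In that case it can also be removed from any contact manifold whose
boundary carries the final dividing set.

A \emph{Lutz twist} along a torus with linear characteristic foliation inserts
the above layer with $n=1$. We write $\Tor(V,\xi,T)$ for the torsion computed
with layers isotopic to a neighbourhood of the torus $T$.

\section{Collected results on bypasses and the contact invariant}

\subsection{Balls and thickened tori}

\noindent{\bf Effect of one bypass}

\begin{lemma}[\cite{El,Ho1,Ho2}]\label{bypass}
{\rm(a)} Tight structures on the ball that agree along the boundary are
isotopic relative to it. If a bypass is attached to a tight ball and the
dividing set stays connected, the result is tight.

{\rm(b)} Suppose that a bypass is attached to a convex torus, and that the
dividing set consists of two essential curves both before and after. The
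bypass is trivial if the slope is unchanged. Otherwise it adds a basic slice.
\end{lemma}

\noindent{\bf Models}

\medskip
Let $E$ be the quotient of $\C$ by a lattice, and give $E\times\R$ the contact
form $\operatorname{Re}(e^{i\theta}dz)$. The characteristic direction
$ie^{-i\theta}$ of $E\times\{\theta\}$ turns clockwise as $\theta$ increases.
If it is rational at $a$ and $b$, let $E[a,b]$ be $E\times[a,b]$ with each
boundary torus perturbed to be convex with two dividing curves.

\begin{lemma}[\cite{Gi2,Ho1}]\label{model}
Every basic slice on $E\times[0,1]$ is of the form $E[a,b]$ with $0<b-a<\pi$.
Stacking $E[a,b]$ and $E[b,c]$, by a map isotopic to the identity of $E$ that
respects the coorientations, gives $E[a,c]$. If $b-a\notin\pi\Z$, Dehn twists
along $E$ do not change the isotopy class of $E[a,b]$ relative to the boundary.
\end{lemma}

\subsection{The twisted contact invariant}

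Let $\F=\Z/2$. For a balanced sutured manifold $(M,\Gamma)$, put
$$H(M)=SFH\bigl(-M,-\Gamma;\F[H_2(M;\Z)]\bigr).$$
This module is a direct sum indexed by the relative Spin$^c$ structures. A
contact structure with dividing set $\Gamma$ has an invariant $c(M)\in H(M)$.
It lies in the summand of its Spin$^c$ structure, and it vanishes if the
structure is overtwisted \cite{HKM3,GH}. Disjoint unions give tensor products
over $\F$.

The invariant, the maps below and the identities between them are defined up
to a unit of the group ring on each Spin$^c$ summand.

\medskip
\noindent{\bf Gluing maps}

\begin{theorem}[\cite{HKM4,JZ1}; \cite{GH,JZ2} for the coefficients]\label{glue}
Let $M\subset\operatorname{Int}M'$. A contact structure $\zeta$ on
$M'\setminus\operatorname{Int}M$, whose dividing set is given by the sutures,
induces an $\F[H_2(M)]$-linear map $H(M)\to H(M')$. This map depends only on
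the isotopy class of $\zeta$, and successive inclusions give composite maps.
It sends $c(M,\xi)$ to $c(M',\xi\cup\zeta)$, and the summand of a Spin$^c$
structure to the summand of its extension by $\zeta$. Invariant collars and
contact $1$-handles induce isomorphisms.
\end{theorem}

\begin{theorem}[Honda; {\cite[Theorem~6.2]{EVZ}}]\label{triangle}
The three gluing maps of a bypass triangle form an exact triangle.
\end{theorem}

\noindent{\bf Gluing two regions}

\medskip
Let $P_+$ and $P_-$ be homeomorphic components of $R_+$ and $R_-$ in
$\partial M$. Shrink them slightly, then push one finger across $\Gamma$ from
each of their boundary circles. The two resulting surfaces are disjoint and
have $\partial$-parallel dividing sets of opposite signs. By Giroux
flexibility we may make their boundaries Legendrian and identify them. This
produces a contact manifold $M'$ with convex boundary, and a convex surface
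$P\subset M'$ with $\partial$-parallel dividing set along which $M'$ cuts open
to $M$ \cite{HKM2}.

\begin{theorem}[{\cite[Theorem~1.3]{Ju}, \cite[Theorem~6.2]{HKM3}}]\label{decomp}
Let $P\subset M'$ be a connected, properly embedded convex surface with
non-empty Legendrian boundary. Suppose that its dividing set is
$\partial$-parallel and meets every component of $\partial P$. Let $M$ be $M'$
cut along $P$. Then $H(M)\otimes_{\F[H_2(M)]}\F[H_2(M')]$ is a direct summand
of $H(M')$, and $c(M)\otimes1=c(M')$.
\end{theorem}

The references state Theorems~\ref{triangle} and~\ref{decomp} with constant
coefficients, so we explain why their proofs cover ours. The twisted theory
counts the same holomorphic curves, each weighted by the value of a fixed
$2$-cocycle on its domain. Up to contact $1$-handles, a bypass triangle is a
surgery triangle \cite[proof of Theorem~5.2]{BS}. The knot lies in the
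handlebody formed by the handles and a neighbourhood of the disc. We take the
cocycle to vanish on this handlebody, so the local counts that give exactness
\cite[Section~9]{OS} are unchanged. In Theorem~\ref{decomp}, the summand is
identified by a bijection between generators of two nice diagrams. It matches
the bigons and rectangles, compatibly with the inclusion $M\subset M'$ and
hence with the weights, and it matches the generators that represent the
contact classes.

We say that $M'$ is \emph{assembled} from $M$ if it is obtained by attaching
contact $1$-handles and undoing cuts as in Theorem~\ref{decomp}. At each step
$H_2(M)\to H_2(M')$ is injective, because $H_2(P)=0$. The larger group ring is
therefore free over the smaller one, with a basis containing $1$. This gives:

\begin{lemma}\label{retract}
If $M'$ is assembled from $M$, there is an $\F[H_2(M)]$-linear map
$H(M')\to H(M)$ that sends $c(M')$ to $c(M)$.
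\end{lemma}

\noindent{\bf Effect of a Lutz twist}

\begin{lemma}[{\cite[Lemmas~13, 14, Theorem~15]{GH}}]\label{lutz}
Let $B$ be a basic slice, and write $\F[H_2(B)]=\F[t^{\pm1}]$. The Spin$^c$
summand containing $c(B)$ is free of rank one, and $c(B)$ generates it. Each
Lutz twist along a torus parallel to the boundary multiplies the invariant by
$t+1$.
\end{lemma}

\section{Reduction of the problem to manifolds with boundary}

Let $M$ be a compact connected contact manifold whose boundary is convex and
has a connected dividing set. Then $R_+$ and $R_-$ have one boundary circle
each and the same genus. Glue them together. We obtain a manifold $M'$ bounded
by a convex torus, and a convex surface $P\subset M'$ whose negative region is
a half-disc. Since $\partial P$ meets the dividing set of $\partial M'$ twice,
and the two dividing arcs cross the annulus $\partial M'\setminus\partial P$,
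there are two dividing curves on $\partial M'$. Each meets $\partial P$ once.

Take a convex torus with two essential dividing curves, and remove a small
disc centred on one of them. Let $F$ be the resulting convex surface, with
Legendrian boundary, and give $F\times S^1$ the corresponding $S^1$-invariant
contact structure. Put
$$V(M)=M'\cup(F\times S^1).$$
Here $\partial P$ is identified with $\partial F\times\{*\}$, in such a way
that the negative half-disc of $P$ is adjacent to the negative region of $F$.
This closed contact manifold contains $M$. Its construction involves only the
germ of the contact structure along $\partial M$.

\begin{lemma}\label{cover}
The manifold $V(M)$ has an infinite cyclic cover to which $M$ lifts, and which
is exhausted by compact sets $K_n$ with the following property. Each $K_n$
contains $n$ lifts of $M$, and has a contact embedding in a manifold $Z_n$
assembled from these $n$ copies of $M$.
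\end{lemma}

\begin{proof}
Let $b\subset F$ be a Legendrian simple closed curve that meets each dividing
curve of the original torus once. Intersection with $b\times S^1$ defines the
cover, which is trivial over $M'$. The surface $F$ unwraps to an infinite
cylinder with holes. Its negative region is a strip, and the holes lie along
one edge of this strip.

Take the part of the cylinder between two lifts of $b$ that enclose $n$ holes.
Let $K_n$ be its product with $S^1$, together with the $n$ adjacent copies of
$M'$. Now cap one of the two lifts of $b$ with a convex disc containing one
dividing arc. The two edges of the strip join up. We get a surface $F_n$ which
is a disc with one dividing arc, with $n$ holes made along that arc. Thus $K_n$
embeds in
$$Z_n=(F_n\times S^1)\cup(n\text{ copies of }M').$$

Let $P_n\subset Z_n$ be the union of $F_n\times\{*\}$ and the $n$ copies of
$P$. At each hole the dividing arc is continued by that of $P$, and the
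negative region gains a half-disc. So $P_n$ is convex, and its dividing set is
a single $\partial$-parallel arc.

For $n=1$, the product $F_1\times S^1$ is an invariant collar of $\partial M'$.
Hence $Z_1$ cut along $P_1$ is $M$. In general, $F_n$ consists of $n$ copies of
$F_1$ joined by $n-1$ bands, with one dividing arc running along each band. The
product of such a band with an interval is a contact $1$-handle. Therefore
$Z_n$ cut along $P_n$ consists of $n$ copies of $M$ joined by contact
$1$-handles.
\end{proof}

\begin{lemma}\label{closed}
If $c(M)\neq0$, then $V(M)$ is tight. If moreover $M$ is irreducible and
contains an incompressible torus, then $V(M)$ is irreducible, and the inclusion
of $M$ is injective on $\pi_1$ and on $H_2$.
\end{lemma}

\begin{proof}
Since $\F$ is a field, $c(M)^{\otimes n}\neq0$. By Lemma~\ref{retract},
$c(Z_n)\neq0$, so $Z_n$ is tight. An overtwisted disc in $V(M)$ would lift to
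some $K_n\subset Z_n$. Hence $V(M)$ is tight.

An irreducible sutured manifold with a tight contact structure is taut
\cite{HKM1}, so $R_\pm$ are incompressible in $M$. Thus $M'$ is irreducible and
$\pi_1(M)$ injects in $\pi_1(M')$. As this group contains $\Z^2$, the manifold
$M'$ is not a solid torus, and its boundary is incompressible. So $V(M)$ is the
union of two irreducible manifolds along an incompressible torus. This gives
irreducibility and injectivity on $\pi_1$. Finally $H_2(M)$ injects in
$H_2(M')$. The latter injects in $H_2(V(M))$ by the Mayer--Vietoris sequence,
because the torus bounds on both sides.
\end{proof}

\section{Construction of the examples}

\subsection{Six dividing sets on a torus}

Let $\omega=e^{2\pi i/3}$ and $E=\C/(1-\omega)\Z[\omega]$. The triangular
lattice $\Z[\omega]$ projects to three points of $E$, the classes of $0,1,2$.
All indices below are taken modulo $3$.

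Let $\Delta_0$ be the triangle with vertices $0,1,1+\omega$, and let
$\Delta_j=\omega^j\Delta_0$. In $E$ these three triangles have the same
vertices and are otherwise disjoint. Denote by $e_j^x$ the edge of $\Delta_j$
from the vertex $x$ to the vertex $x+1$. Its displacement vector is
$\omega^{j+x}$. The edges $e_j^0,e_j^1,e_j^2$ follow each other
counterclockwise around $\Delta_j$.

Thicken the vertices to discs and the nine edges to bands. To a \emph{state}
$(x_0,x_1,x_2)\in(\Z/3)^3$ we associate the dividing set whose positive region
is the union of the three vertex discs and the three bands $e_j^{x_j}$.

Let $D_j$ be a small neighbourhood of the union of the three bands around
$\Delta_j$ and the face that they enclose. The discs $D_0,D_1,D_2$ are
disjoint, and outside them the dividing set does not depend on the state. In
$D_j$ it consists of three parallel chords: the two sides of the chosen band,
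and an arc at the opposite vertex. We regard $E$ as the top of $E\times[0,1]$.
Then a bypass attached along $D_j$ replaces $x_j$ by $x_j+1$.

If exactly two of the $x_j$ are equal, say $x_j=x_l=x$, the chosen edges form a
cycle of length two with a pendant edge. The dividing set then consists of two
essential curves, of direction
\begin{equation}\label{direction}
\omega^{x}(\omega^j-\omega^l).
\end{equation}
A subset $A\subset\Z/3$ will stand for the state with $x_j=1$ if $j\in A$, and
$x_j=0$ otherwise. We write $12$ for $\{1,2\}$, and so on. Formula
\eqref{direction} applies to the six proper non-empty subsets.

\begin{lemma}\label{hexagon}
The bypasses $1\to12$, $2\to20$ and $0\to01$ are trivial. The bypasses
$$1\to01,\qquad 0\to20,\qquad 2\to12$$
add basic slices. For a suitable $a$, these are respectively
$$E[a,a+\tfrac{2\pi}3],\qquad E[a+\tfrac{2\pi}3,a+\tfrac{4\pi}3],\qquad
E[a+\tfrac{4\pi}3,a+2\pi].$$
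\end{lemma}

\begin{proof}
By \eqref{direction}, the states $1$ and $12$ both have direction
$\pm(1-\omega^2)$, of argument $\pi/6$ modulo $\pi$. The state $01$ has
direction $\omega-\omega^2$, of argument $\pi/2$. By Lemma~\ref{bypass}, the
bypass $1\to12$ is trivial and $1\to01$ adds a basic slice. To bring the first
line to the second clockwise, one must turn through $2\pi/3$. So this slice is
$E[a,a+2\pi/3]$ for some $a$.

The rotation $z\mapsto\omega^{-1}z$ of $E$ sends $e_j^x$ to $e_{j-1}^x$. It
therefore sends the state $A$ to the state $A-1$, respecting the signs of the
regions. It also carries the form $\operatorname{Re}(e^{i\theta}dz)$ to
$\operatorname{Re}(e^{i(\theta+2\pi/3)}dz)$. Applying it once and twice gives
the other assertions.
\end{proof}

\subsection{A manifold that absorbs Lutz twists}

Let $L$ be the basic slice of the bypass $2\to12$. Its top is in the state
$12$. Let $L'$ be the basic slice of the bypass $1\to01$, with the trivial
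bypass $0\to01$ removed. Its top is in the state $0$. We denote by $D_j$ and
$D'_j$ the discs in the tops of $L$ and $L'$.

Number the endpoints of the chords $1,\dots,6$ clockwise on $\partial D_j$, and
$1',\dots,6'$ counterclockwise on $\partial D'_j$. Do this so that the middle
chord is as follows:
\begin{equation}\label{states}
\begin{array}{c|ccc}
\text{state of the disc}&0&1&2\\ \hline
D_j&25&36&14\\
D'_j&3'6'&2'5'&1'4'
\end{array}
\end{equation}
After adding $3$ to the primed labels if necessary, the boundary arcs from $1$
to $2$ and from $1'$ to $2'$ have opposite signs. Identify $D_j$ with $D'_j$ by
a reflection sending $i$ to $i'$. It matches the states $0,1$ of one disc with
the states $1,0$ of the other.

Contact structures on the two thickened tori can thus be glued along the three
discs whenever their states are complementary subsets of $\Z/3$. Let $W$ be the
contact manifold with convex boundary obtained in this way from $L$ and $L'$.
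Let $T_1\subset L$ and $T_2\subset L'$ be level tori of the two models.

\begin{lemma}\label{absorb}
The contact structure of $W$ is isotopic, relative to the boundary, to the one
obtained from it by a Lutz twist along $T_1$ and a Lutz twist along $T_2$. Its
torsion along each of these tori is infinite.
\end{lemma}

\begin{proof}
A bypass from state $0$ to state $1$ adds a tight ball to one of the discs. The
same ball, read in the opposite direction, is a bypass from state $0$ to state
$1$ for the disc on the other side. Removing it from one side and attaching it
to the other only displaces the cutting disc. The isotopy class of the glued
structure does not change. Perform the following six exchanges:
$$\begin{array}{c|ccccccccccccc}
L&12&\supset&1&\subset&01&\supset&0&\subset&20&\supset&2&\subset&12\\
L'&0&\subset&20&\supset&2&\subset&12&\supset&1&\subset&01&\supset&0
\end{array}$$
By Lemma~\ref{hexagon}, each bypass is trivial for the side from which it is
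removed. All six exchanges are therefore possible.

By Lemmas~\ref{hexagon} and~\ref{model}, they replace $L=E[a-2\pi/3,a]$ by
$E[a-2\pi/3,a+2\pi]$. They replace $L'=E[a,a+2\pi/3]$ by
$E[a,a+2\pi/3+2\pi]$. The discs have returned to their initial states, so this
is the required isotopy. The six exchanges can be repeated indefinitely.
\end{proof}

The essential point is that $W$ is nevertheless tight. We shall prove more.

\begin{theorem}\label{nonzero}
$c(W)\neq0$.
\end{theorem}

\subsection{The sequence of closed examples}

We now deduce Theorem~\ref{main} from Theorem~\ref{nonzero}.

Let $B$ be a basic slice with a level torus $T_0$. Let $B_k$ be the result of
$k$ Lutz twists along $T_0$. Take two further basic slices $B^-$ and $B^+$.
Glue the negative annulus in the bottom of $B_k$ to a positive annulus in
$\partial B^-$, and the positive annulus in its top to a negative annulus in
$\partial B^+$. Call the result $N_k$. The torus $T_0$ cuts $N_k$ into two
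products of a pair of pants with a circle. Their fibres have the two boundary
slopes of $B$, which are distinct.

Fix $q\geq0$. Take the disjoint union of $W$, $N_k$ and $q$ more basic slices.
Attach contact $1$-handles, each joining two different components of the
dividing set, until that set is connected. We make the same choices for all
$k$, and call the result $M_k$. It is irreducible. By Theorem~\ref{nonzero} and
Lemmas~\ref{retract} and~\ref{lutz}, $c(M_k)\neq0$.

The closed manifolds $V(M_k)$ are one manifold $V$, with contact structures
$\xi_k$. By Lemma~\ref{closed}, $V$ is irreducible, the tori $T_0,T_1,T_2$ are
incompressible, and every $\xi_k$ is tight. By Lemma~\ref{absorb},
$$\Tor(V,\xi_k,T_1)=\Tor(V,\xi_k,T_2)=\infty.$$

\begin{lemma}\label{finite}
$k\leq\Tor(V,\xi_k,T_0)\leq k+1$.
\end{lemma}

\begin{proof}
The lower bound is clear. Consider a layer of torsion $m\geq1$ isotopic to a
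neighbourhood of $T_0$. Lift the layer and the isotopy to the cover of
Lemma~\ref{cover}. They lie in some $K_n\subset Z_n$, and the isotopy ends in
one of the copies of $B_k$. Let $v$ be the variable of this copy.

The layer contains a basic slice with $m-1$ Lutz twists. By Lemma~\ref{lutz}
and Theorem~\ref{glue}, $c(Z_n)$ is divisible by $(v+1)^{m-1}$.

On the other hand, $Z_n$ is assembled from a disjoint union $B_k\sqcup Q$, where
$B_k$ is the chosen copy and $c(Q)\neq0$. Apply Lemma~\ref{retract}, and then
project to the Spin$^c$ summand of $c(B)$. This gives an
$\F[v^{\pm1}]$-linear map
$$H(Z_n)\longrightarrow\F[v^{\pm1}]\otimes_\F H(Q)$$
that sends $c(Z_n)$ to $(v+1)^k\otimes c(Q)$. Hence $m-1\leq k$.
\end{proof}

The torus $T_0$ belongs to the Jaco--Shalen--Johannson family of $V$. Indeed,
the two fibres on either side of it are independent elements of $\pi_1(T_0)$,
and the centraliser of each contains a non-abelian free group. A torus outside
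the family is a non-peripheral torus in a Seifert piece, and there only the
direction of the fibre can have this property.

Let $\tau_k$ be the largest finite value of $\Tor(V,\xi_k,T)$ as $T$ runs over
this finite family. Diffeomorphisms preserve the family up to isotopy, so
$\tau_k$ depends only on the isomorphism class of $\xi_k$. By
Lemma~\ref{finite}, $\tau_k\geq k$. The structures $\xi_k$ therefore fall into
infinitely many isomorphism classes. Finally $b_2(V)\geq q$ by
Lemma~\ref{closed}, so varying $q$ gives infinitely many manifolds. This proves
Theorem~\ref{main}.

\section{Proof of Theorem~\ref{nonzero}}

\subsection{Gluing along one disc}

Let $M$ be a sutured manifold with two disjoint discs $D$ and $D'$ in its
boundary, labelled and identified as in \eqref{states}. Write $M(x,y)$ for $M$
with these discs in the states $x$ and $y$, and put $H(x,y)=H(M(x,y))$. Let $G$
be the manifold obtained by gluing $D$ to $D'$. Both $M(1,0)$ and $M(0,1)$ give
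the same sutured manifold $G$, and $H_2(G)=H_2(M)$. As in the proof of
Lemma~\ref{absorb}, we have a commutative square of gluing maps
$$\begin{array}{ccc}
H(0,0)&\xrightarrow{\ \varphi\ }&H(1,0)\\[2pt]
{\scriptstyle\psi}\big\downarrow&&\big\downarrow{\scriptstyle\alpha}\\[2pt]
H(0,1)&\xrightarrow{\ \beta\ }&H(G),
\end{array}$$
in which $\varphi$ and $\psi$ are bypass maps. All these maps are injective on
Spin$^c$ structures. We choose the units so that $\alpha\varphi=\beta\psi$.

A Spin$^c$ structure on $G$ has an Euler number on $D$, relative to the tangent
field of the Legendrian curve $\partial D$. If it comes from $M$, this number
is $\chi(R_+\cap D)-\chi(R_-\cap D)$. It is $0$ for three parallel chords, and
$\pm2$ for three $\partial$-parallel chords. Let $H^0(G)$ be the part of $H(G)$
with Euler number zero. It contains the images of $\alpha$ and $\beta$.

\begin{lemma}\label{disc}
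{\rm(a)} If $\alpha(p)=\beta(p')$, there is $w\in H(0,0)$ with $\varphi(w)=p$
and $\psi(w)=p'$.

{\rm(b)} If $\ker\varphi\cap\ker\psi=0$, the images of $\alpha$ and $\beta$
generate $H^0(G)$.

{\rm(c)} If $\varphi$ is an isomorphism, then $\beta$ is an isomorphism onto
$H^0(G)$. If $\psi$ is an isomorphism, then $\alpha$ is an isomorphism onto
$H^0(G)$.
\end{lemma}

\begin{proof}
We compare $G$ with manifolds whose sutures are simpler near $D$.

\medskip\noindent\emph{Necks.}
View $G$ as $M$ with a $1$-handle joining $D$ to $D'$. A \emph{neck} is a
choice of sutures on the lateral annulus of this handle. We record a neck by
listing the pairs of endpoints that it joins. The curve $\partial D$ is the
same for all necks, so $H^0$ is defined for each of them. Bypass maps within
the annulus preserve the Euler number.

Suppose that a neck contains three consecutive arcs $ai',bj',ck'$ crossing the
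annulus, with $a,b,c$ in clockwise order. They belong to the bypass triangle
\begin{equation}\label{rule}
\{ak',bc,i'j'\}\longrightarrow\{ai',bj',ck'\}\longrightarrow\{ci',ab,j'k'\}
\longrightarrow\{ak',bc,i'j'\}.
\end{equation}
By edge rounding, the neck of $G$ joins $i$ to $(i+1)'$. Applying \eqref{rule}
to $34',45',56'$ gives a triangle $G'\to G\to G''\to G'$, with necks
$$\begin{array}{ll}
G':&61',\ 12',\ 23',\ 36',\ 45,\ 4'5',\\
G:&61',\ 12',\ 23',\ 34',\ 45',\ 56',\\
G'':&61',\ 12',\ 23',\ 54',\ 34,\ 5'6'.
\end{array}$$

\noindent\emph{The modules of $G'$ and $G''$.}
A neck with only two crossing arcs is that of a contact $1$-handle. Apply
\eqref{rule} to the arcs $23',36',61'$ of $G'$. The preceding term is $M(1,0)$
with a contact $1$-handle. The following term is also $M$ with a contact
$1$-handle, but now the chords of $D$ are $23,45,61$. They are
$\partial$-parallel, so $H^0$ vanishes for this term.

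Next apply \eqref{rule} to the arcs $12',23',54'$ of $G''$. The preceding term
is $M(0,2)$ with a contact $1$-handle. In the following term the chords of $D$
are $12,34,56$, and again $H^0$ vanishes. Theorems~\ref{glue}
and~\ref{triangle} give isomorphisms
\begin{equation}\label{isos}
H(1,0)\xrightarrow{\ \sim\ }H^0(G'),\qquad
H(0,2)\xrightarrow{\ \sim\ }H^0(G'').
\end{equation}

\noindent\emph{The maps.}
For any neck, push $M(x,y)$ into the interior of the glued manifold. Its
complement is the union of a collar over $\partial M\setminus(D\cup D')$ and a
ball. Give the collar the invariant contact structure. After rounding edges,
the dividing set of the ball is formed by joining the endpoint $i$ of the neck
to the point $i+1$ of $D$, and the endpoint $i'$ to the point $(i-1)'$ of $D'$.

When this dividing set is connected, the tight structure on the ball defines a
gluing map, which we call \emph{canonical}. By Lemma~\ref{bypass}(a), composing
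a canonical map with a bypass map on $D$, on $D'$ or on the neck gives the
canonical map, provided that the new dividing set is connected. The maps
$\alpha$, $\beta$ and those of \eqref{isos} are canonical. The dividing set is
also connected in the next three cases, where it visits the endpoints of the
neck in the order shown:
$$\begin{array}{ll}
M(0,0)\to G':&2,\,3,\,6',\,5',\,4',\,1',\,6,\,5,\,4,\,1,\,2',\,3';\\
M(0,2)\to G':&2,\,3,\,6',\,1',\,6,\,5,\,4,\,1,\,2',\,5',\,4',\,3';\\
M(0,1)\to G'':&2,\,3,\,4,\,1,\,2',\,1',\,6,\,5,\,4',\,5',\,6',\,3'.
\end{array}$$

Write the exact triangle of the disc $D'$ as
\begin{equation}\label{first}
H(0,0)\xrightarrow{\psi}H(0,1)\xrightarrow{\psi'}H(0,2)
\xrightarrow{\psi''}H(0,0).
\end{equation}
By the first two cases, the composites $M(0,2)\to G''\to G'$ and
$M(0,2)\to M(0,0)\to M(1,0)\to G'$ both induce the canonical map. By the third,
so do $M(0,1)\to G\to G''$ and $M(0,1)\to M(0,2)\to G''$. Under the
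isomorphisms \eqref{isos}, the exact triangle of $G'',G',G$ thus becomes
\begin{equation}\label{second}
H(0,2)\xrightarrow{\varphi\psi''}H(1,0)\xrightarrow{\alpha}H^0(G)
\xrightarrow{\delta}H(0,2),\qquad\text{with }\delta\beta=\psi'.
\end{equation}

\noindent\emph{Conclusion.}
If $\alpha(p)=\beta(p')$, then $\psi'(p')=\delta\alpha(p)=0$. By \eqref{first},
$p'=\psi(w')$ for some $w'$. Then $\alpha(p-\varphi(w'))=0$, so by
\eqref{second} $p-\varphi(w')=\varphi\psi''(z)$ for some $z$. The element
$w=w'+\psi''(z)$ proves (a).

For $g\in H^0(G)$, the element $\psi''\delta(g)$ is killed by both $\varphi$
and $\psi$. Under the hypothesis of (b) it is zero. Hence
$\delta(g)=\psi'(p')=\delta\beta(p')$ for some $p'$, and $g-\beta(p')$ lies in
the image of $\alpha$. This proves (b). Assertion (c) follows from (a), (b) and
$\alpha\varphi=\beta\psi$.
\end{proof}

\subsection{The first two discs}

We return to $L$ and $L'$. The coefficient ring is
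$\Lambda=\F[s^{\pm1},t^{\pm1}]$, where $s$ and $t$ correspond to $T_1$ and
$T_2$. It does not change as the discs are glued. For $A,A'\subset\Z/3$, let
$[A|A']$ be the module of $L\sqcup L'$ with the tops in the states $A$ and
$A'$. The sutures on the bottoms are kept fixed.

\begin{lemma}\label{vanish}
If $A$ or $A'$ is empty or equal to $\Z/3$, then $[A|A']=0$.
\end{lemma}

\begin{proof}
By \eqref{direction} and Lemma~\ref{bypass}(b), the bypasses
$(1,0,0)\to(2,0,0)$ and $(2,1,1)\to(0,1,1)$ are trivial. They induce
isomorphisms. The third terms of their triangles are $(0,0,0)$ and $(1,1,1)$,
whose modules therefore vanish.
\end{proof}

Glue the discs of index $0$ and $1$, and leave $D_2$ and $D'_2$ in the states
$x$ and $y$. Let $J(x,y)$ be the part of the resulting module with Euler number
zero on $D_0$ and on $D_1$. Maps supported at one disc preserve the Euler
numbers at the others, so Lemma~\ref{disc} applies to such parts. Maps
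supported at different discs commute, by Theorem~\ref{glue}.

\begin{lemma}\label{two}
The gluing maps $[12|0]\to J(1,0)$ and $[0|12]\to J(0,1)$ are isomorphisms. The
images of $[1|0]$ and $[0|1]$ generate $J(0,0)$.
\end{lemma}

\begin{proof}
First glue only $D_0$ to $D'_0$. For the relevant states of the other discs,
the table lists the three modules to which Lemma~\ref{disc} is applied. Its
last column gives the one that maps isomorphically onto $H^0$.
$$\begin{array}{cc|ccc|c}
D_2,D'_2&D_1,D'_1&H(0,0)&H(1,0)&H(0,1)&H^0\\ \hline
(1,0)&(0,0)&[2|\emptyset]&[20|\emptyset]&[2|0]&[2|0]\\
(1,0)&(1,0)&[12|\emptyset]&[012|\emptyset]&[12|0]&[12|0]\\
(1,0)&(0,1)&[2|1]&[20|1]&[2|01]&[2|01]\\ \hline
(0,0)&(0,0)&[\emptyset|\emptyset]&[0|\emptyset]&[\emptyset|0]&0\\
(0,0)&(1,0)&[1|\emptyset]&[01|\emptyset]&[1|0]&[1|0]\\
(0,0)&(0,1)&[\emptyset|1]&[0|1]&[\emptyset|01]&[0|1]
\end{array}$$
Each row follows from Lemma~\ref{disc}(c). In the third row, $\varphi$ is
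induced by the trivial bypass $2\to20$. In the others, $\varphi$ or $\psi$ is a
map between zero modules.

Now glue $D_1$ to $D'_1$. For the first three rows, the new map $\psi$ is
$[2|0]\to[2|01]$. It is induced by a trivial bypass, so Lemma~\ref{disc}(c)
gives $J(1,0)\simeq[12|0]$. Exchanging the roles of $L$ and $L'$ gives
$J(0,1)\simeq[0|12]$. For the last three rows, the source of the new maps
$\varphi$ and $\psi$ is zero, and Lemma~\ref{disc}(b) gives the last assertion.
\end{proof}

\subsection{The third disc}

It remains to compute the maps $\varphi:J(0,0)\to J(1,0)$ and
$\psi:J(0,0)\to J(0,1)$ of the third pair of discs. We identify their targets
with $[12|0]$ and $[0|12]$ by Lemma~\ref{two}.

On $[1|0]$, the map $\varphi$ is given by the isomorphism
$\iota:[1|0]\to[12|0]$ of a trivial bypass. Likewise $\psi$ is given on $[0|1]$
by an isomorphism $\iota':[0|1]\to[0|12]$.

On $[0|1]$, the map $\varphi$ is given by the composite
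$$\rho:\ [0|1]\to[20|1]\xleftarrow{\sim}[2|1]\to[2|01]\xleftarrow{\sim}[2|0]
\to[12|0].$$
Indeed, the first arrow is the bypass along $D_2$. The two arrows leaving
$[2|1]$ have the same composite to $J(1,0)$, by the commutative square for
$D_0$. The same holds for the two arrows leaving $[2|0]$, by the square for
$D_1$. The arrows pointing left are trivial bypasses and can be inverted. In
the same way, $\psi$ is given on $[1|0]$ by
$$\rho':\ [1|0]\to[1|20]\xleftarrow{\sim}[1|2]\to[01|2]\xleftarrow{\sim}[0|2]
\to[0|12].$$

Consider the endomorphism $\Theta=\rho\,\iota'^{-1}\rho'\,\iota^{-1}$ of
$[12|0]$. On the two factors it runs through the states
$$12,\ 1,\ 01,\ 0,\ 20,\ 2,\ 12\qquad\text{and}\qquad
0,\ 20,\ 2,\ 12,\ 1,\ 01,\ 0.$$
These are the two sequences of Lemma~\ref{absorb}, and each adds one Lutz
twist. Put $c=c(L)\otimes c(L')$. By Lemma~\ref{lutz}, the Spin$^c$ summand
containing $c$ is the free module $\Lambda c$, and
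$$\Theta(c)=u\,(s+1)(t+1)\,c$$
for some unit $u$ of $\Lambda$, that is, for some monomial. This unit absorbs
all the ambiguities in the gluing maps.

The invariant $c(W)$ is the image of $c$ under the last gluing. Suppose that it
vanishes. By Lemma~\ref{disc}(a), there is $w\in J(0,0)$ with $\varphi(w)=c$
and $\psi(w)=0$. By Lemma~\ref{two}, $w$ is the sum of the images of elements
$w_1\in[1|0]$ and $w_0\in[0|1]$. Thus
$$\iota(w_1)+\rho(w_0)=c,\qquad\rho'(w_1)+\iota'(w_0)=0.$$
All the gluing maps involved are injective on Spin$^c$ structures. We may
therefore keep only the components of $w$, $w_1$ and $w_0$ that correspond to
the Spin$^c$ structure of $c$. Then $\iota(w_1)=\lambda c$ for some
$\lambda\in\Lambda$. Eliminating $w_0$ gives $(1+\Theta)(\lambda c)=c$, so
$$\lambda\,\bigl(1+u(s+1)(t+1)\bigr)=1.$$
The Laurent polynomial $u(s+1)(t+1)$ has four terms. Hence $1+u(s+1)(t+1)$ has
at least three terms, and it is not a unit of $\Lambda$. This contradiction
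proves Theorem~\ref{nonzero}, and with it Theorem~\ref{main}.\qed

\end{document}
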